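# A second-order Pólya–Szegő principle: symmetry of biharmonic ground states and Rayleigh's conjecture for the clamped plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct a radial symmetrization that preserves any one prescribed nonzero integral $\int G(u)$ and decreases $\int|\Delta u|^2$. The decrease is strict unless $u$ is already radial. No sign, parity or convexity assumption is made on $u$ or $G$. It follows that all ground states of $\Delta^2u+\gamma u=f(u)$ are radial for general $f$, including nonlinearities of critical exponential growth in $\mathbb R^4$ below the Adams threshold. The same principle proves Rayleigh's conjecture for the clamped plate in all dimensions $n\ge 4$. The conjecture was open for $n\ge6$.

## 1. Introduction

Schwarz symmetrization decreases $\int|\nabla u|^2$, but it does not even preserve the space $H^2$. The lack of a substitute is the common obstacle in the two problems below.

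We write $2^*=2n/(n-4)$, with $2^*=\infty$ if $n=4$. "Radial" means radially symmetric about some point.

### 1.1. Known results

**Ground states.** For $\gamma>0$ consider
$$\Delta^2u+\gamma u=f(u),\qquad u\in H^2(\mathbb R^n).\tag{1.1}$$
Its action is $I(u)=\frac12\|\Delta u\|_2^2+\frac\gamma2\|u\|_2^2-\int F(u)$, where $F(t)=\int_0^tf$. A *ground state* is a nonzero solution of least action among all nonzero solutions.

Let $n=4$ and let $f$ grow like $e^{\alpha_0t^2}$. Under the Ambrosetti–Rabinowitz condition and further assumptions, Chen, Lu and Zhu [12] obtained a ground state whenever $\gamma$ is below the Adams ratio
$$\gamma^*=\sup\Big\{\frac{2\int F(u)}{\|u\|_2^2}:\ 0\ne u\in H^2(\mathbb R^4),\ \|\Delta u\|_2^2\le\frac{32\pi^2}{\alpha_0}\Big\}.\tag{1.2}$$
Earlier [11], they had obtained a radial solution for $\gamma<\gamma^*_{\rm rad}$, the same supremum over radial functions. These papers do not decide, for general $f$, whether the two thresholds agree or whether the ground states are radial.

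Symmetry is a problem even for pure powers. Consider
$$\Delta^2u-\beta\Delta u+\gamma u=|u|^{p-2}u .$$
Ground states are known to be radial in two cases:

* when $\beta\ge2\sqrt\gamma$, so that the equation is a cooperative system (see [5]);
* when $\beta\geq 0$ and $p$ is an even integer, by Fourier rearrangement (Boulenger–Lenzmann [6], Lenzmann–Sok [17]).

Fourier rearrangement applies when $F$ is a power series in $u^2$ with nonnegative coefficients. Lenzmann and Weth [18] proved symmetry breaking for certain $\beta<0$, and they expected none for $\beta\ge0$.

**Clamped plates.** For an open set $\Omega$ of finite positive measure and $1\le q<2^*$, put
$$\Lambda_q(\Omega)=\inf_{0\ne u\in H^2_0(\Omega)}\frac{\|\Delta u\|_2^2}{\|u\|_q^2}.$$
Let $\Omega^*$ be a ball with $|\Omega^*|=|\Omega|$. Rayleigh's conjecture, stated for the plane in 1877, is that $\Lambda_2(\Omega)\ge\Lambda_2(\Omega^*)$.

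Nadirashvili [22] proved it for $n=2$, and Ashbaugh and Benguria [2] for $n=2,3$. Ashbaugh and Laugesen [3] showed that the same method gives only a nonsharp bound for $n\ge4$. In November 2026, Suragan [26] and Dai, Sun and Zhang [13] proved the cases $n=4,5$, and showed that their construction fails for $n=6$. Bucur and Laugesen [8] proved the planar inequality for all $q$. Their higher-dimensional conjecture includes the inequality $\Lambda_q(\Omega)\ge\Lambda_q(\Omega^*)$ for all $1\le q<2^*$.

### 1.2. New results

Let $\mathbb S$ be the unit sphere of $\mathbb R^n$, let $\omega$ be its area, and let $\sigma$ be its uniform probability measure. Let $\mathcal D$ be the set of convex functions $d:\mathbb R^n\to\mathbb R$ with $|\nabla d|=1$ a.e. For $u\in H^2(\mathbb R^n)$ define
$$\mathcal R_d(u)=\int_{\mathbb R^n}\operatorname{dist}\big(D^2u,\ \operatorname{span}\{\mathrm{Id},\nabla d\otimes\nabla d\}\big)^2dx,\qquad \mathcal R(u)=\inf_{d\in\mathcal D}\mathcal R_d(u).$$
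The distance is taken in the Frobenius norm. For complex $u$ we set $\mathcal R_d(u)=\mathcal R_d(\operatorname{Re}u)+\mathcal R_d(\operatorname{Im}u)$. Functions in $H_0^2(\Omega)$ are extended by zero, and we always use Borel representatives.

**Theorem 1 (second-order Pólya–Szegő principle).** *Let $n\ge4$, let $\Omega\subset\mathbb R^n$ be open, and let $\rho\in L^1(\Omega;\mathbb R)$ satisfy $\int_\Omega\rho\ne0$. For a.e. $\theta\in\mathbb S$ there are a ball $B_\theta$, centred at $0$ and of radius in $(0,\infty]$, and a Borel map $\Psi_\theta:B_\theta\to\Omega$ depending only on $|x|$, with the following properties. Write $\phi_\theta=\phi\circ\Psi_\theta$.*

**(a)** *For a.e. $\theta$, $\ \int_{B_\theta}\rho_\theta=\int_\Omega\rho$. If $\Omega=\mathbb R^n$, then $B_\theta=\mathbb R^n$.*

**(b)** *For every Borel function $\phi\ge0$,*
$$\int_{\mathbb S}\int_{B_\theta}\phi_\theta\,dx\,d\sigma\le\int_\Omega\phi\,dx.$$
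*Equality holds if $\rho>0$ a.e. in $\Omega$.*

**(c)** *If $u\in H^2_0(\Omega;\mathbb C)$, then $u_\theta\in H^2_0(B_\theta)$ for a.e. $\theta$, and*
$$\int_{\mathbb S}\|\nabla u_\theta\|_2^2\,d\sigma\le\|\nabla u\|_2^2,\qquad \int_{\mathbb S}\|\Delta u_\theta\|_2^2\,d\sigma\le\|\Delta u\|_2^2-\mathcal R(u).$$

**(d)** *$\mathcal R$ is continuous on $H^2(\mathbb R^n)$, and $\mathcal R(u)=0$ if and only if $u$ is radial.*

The individual functions $u_\theta$ need not be monotone or equimeasurable with $u$. What matters is that (a) holds for almost every single $\theta$, and that $\rho$ may change sign.

**Corollary 2.** *Let $n\ge4$.*

1. *Let $u\in H^2(\mathbb R^n)$, and let $G$ be any real Borel function with $G(u)\in L^1$ and $\int G(u)\ne0$. Then there is a radial $v\in H^2(\mathbb R^n)$, real if $u$ is real, with*
$$\int G(v)=\int G(u),\qquad \|\Delta v\|_2^2\le\|\Delta u\|_2^2-\mathcal R(u).$$
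2. *Let $2<p<2^*$, $\beta\ge0$ and $\gamma>0$. Every minimizer in $H^2(\mathbb R^n;\mathbb C)\setminus\{0\}$ of*
$$\frac{\|\Delta u\|_2^2+\beta\|\nabla u\|_2^2+\gamma\|u\|_2^2}{\|u\|_p^2}$$
*is radial. So is every optimizer of the Gagliardo–Nirenberg inequality $\|u\|_p\le C\|\Delta u\|_2^{\vartheta}\|u\|_2^{1-\vartheta}$, where $\vartheta=\frac{n(p-2)}{4p}$.*

**Theorem 3 (ground states).** *Let $f\in C(\mathbb R)$ satisfy $f(t)=o(t)$ as $t\to0$.*

1. *Let $n=4$ and $\alpha_0>0$, and suppose $f(t)=O(e^{\alpha t^2})$ for every $\alpha>\alpha_0$. Then $\gamma^*=\gamma^*_{\rm rad}$. For $0<\gamma<\gamma^*$, equation (1.1) has a ground state, and every ground state is radial. If $0<\gamma^*<\infty$, every maximizer of (1.2) is radial.*
2. *Let $n\ge5$ and $\gamma>0$. Suppose $f(t)=O(|t|^{p-1})$ as $|t|\to\infty$ for some $2<p<2^*$, and $F(t_0)>\gamma t_0^2/2$ for some $t_0$. Then (1.1) has a ground state, and every ground state is radial.*

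Theorem 3 needs no oddness, no monotonicity of $f(t)/t$, and no Ambrosetti–Rabinowitz condition.

**Theorem 4 (Rayleigh's conjecture).** *Let $n\ge4$, and let $\Omega\subset\mathbb R^n$ be open with $0<|\Omega|<\infty$.*

1. *For every $1\le q<2^*$ we have $\Lambda_q(\Omega)\ge\Lambda_q(\Omega^*)$. If equality holds, then $\Omega$ is a ball up to a null set.*
2. *For every $\beta\ge0$, the first clamped eigenvalue of $\Delta^2-\beta\Delta$ on $\Omega$ is at least that on $\Omega^*$.*
3. *If $n=4$, the Adams supremum $\sup\{\int_\Omega e^{32\pi^2u^2}:u\in H_0^2(\Omega),\ \|\Delta u\|_2\le1\}$ is at most that of $\Omega^*$.*

Together with [2, 22], this proves Rayleigh's conjecture in every dimension. We make no claim about symmetry of ground states for $n\le3$, or about their uniqueness.

### 1.3. Method

We use a function $d\in\mathcal D$ to select disjoint half-lines, one in almost every direction, each carrying the same share of $\rho$ (Section 2). An identity that exchanges the roles of $u$ and $d$ bounds $\|\Delta u\|_2^2$ from below by one-dimensional energies along these half-lines (Section 3). We then convert each half-line into a radial profile, preserving volume, and show that this lowers its energy (Section 4). Section 5 identifies the zeros of $\mathcal R$.

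Several ingredients have known antecedents:

* Bisecting a constraint to prove symmetry is due to Lopes [19] and Mariş [21]. Their reflections do not preserve $H^2$.
* Decomposition into needles goes back to Payne and Weinberger [23]. For the transport version see Klartag [15], and for transport to infinity see Cavalletti and Manini [9].
* The identity in Section 3 rests on the divergence structure of Newton tensors; see Reilly [24].
* For $d(x)=|x|$, our energy inequality reduces to the comparison between the Laplacian and its radial part in [4, 20].

From now on $n\ge4$ and $m=n-1$.

## 2. Decomposition into half-lines

We use Alexandrov's theorem in the following form [27, Theorem 14.25]. If $\varphi$ is a finite convex function, then at a.e. $x$ there is a symmetric matrix $D^2\varphi(x)\ge0$ such that all $\xi\in\partial\varphi(y)$ satisfy
$$\xi=\nabla\varphi(x)+D^2\varphi(x)(y-x)+o(|y-x|).$$
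At such a point $\varphi$ has the corresponding second-order Taylor expansion, and the Hessians of its mollifications converge to $D^2\varphi(x)$.

Let $d\in\mathcal D$, let $D$ be its set of differentiability points, and put $\nu=\nabla d$. The function $d$ is 1-Lipschitz. Since $\nu$ is continuous relative to $D$, we have $|\nu|=1$ on all of $D$.

If $\theta\in\mathbb S\cap\partial d(x)$, then
$$d(x)+\theta\cdot(y-x)\le d(y)\le d(x)+|y-x|.$$
The two bounds touch at $y=x+s\theta$. Hence
$$x+s\theta\in D,\qquad d(x+s\theta)=d(x)+s,\qquad\nu(x+s\theta)=\theta\qquad(s>0).\tag{2.1}$$

The class $\mathcal D$ is compact modulo constants. Indeed, a sequence with $d_k(0)=0$ has a locally uniformly convergent subsequence. By convexity the gradients then converge a.e., so the limit lies in $\mathcal D$.

**Lemma 2.1.** *Let $\rho\in L^1(\mathbb R^n;\mathbb R)$ with $\int\rho=1$. There is $d\in\mathcal D$ such that*
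$$\int_{\nu^{-1}(E)}\rho\,dx=\sigma(E)\quad\text{for all Borel sets }E\subset\mathbb S.\tag{2.2}$$

For $\rho\ge0$ this is an instance of Brenier's theorem [7]. For signed $\rho$ we use a fixed point argument.

*Proof.* Take distinct $\theta_1,\dots,\theta_k\in\mathbb S$ and weights $w_i>0$ with sum $1$. For $\lambda$ in the closed standard simplex, set
$$C_i(\lambda)=\{x:\lambda_ie^{x\cdot\theta_i}>\lambda_je^{x\cdot\theta_j}\text{ for all }j\ne i\},\qquad M_i(\lambda)=\int_{C_i(\lambda)}\rho .$$
For fixed $\lambda$, every $x$ outside finitely many hyperplanes lies in exactly one cell, and it stays in that cell when $\lambda$ is perturbed. So each $M_i$ is continuous, by dominated convergence, and $\sum M_i=1$. Also $M_i(\lambda)=0$ if $\lambda_i=0$.

Let $\eta(\lambda)=\sum_j(w_j-M_j(\lambda))_+$. By Brouwer's theorem, the map
$$\lambda_i\longmapsto\frac{\lambda_i+(w_i-M_i(\lambda))_+}{1+\eta(\lambda)}$$
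has a fixed point. At that point $\eta\lambda_i=(w_i-M_i)_+$ for all $i$.

If $\eta>0$, then $M_i>w_i$ for some $i$. This forces $\lambda_i=0$ and hence $M_i=0$, a contradiction. So $M_i=w_i$ for all $i$. Thus the function
$$\max_{\lambda_i>0}(x\cdot\theta_i+\log\lambda_i)$$
belongs to $\mathcal D$, and its gradient pushes $\rho\,dx$ forward to $\sum w_i\delta_{\theta_i}$.

Let these discrete measures converge weakly to $\sigma$. Compactness and dominated convergence give $d\in\mathcal D$ with $\int\phi(\nabla d)\rho\,dx=\int\phi\,d\sigma$ for all $\phi\in C(\mathbb S)$. This is (2.2). ∎

**Lemma 2.2.** *Let $\rho$ and $d$ be as in Lemma 2.1. There are a Borel set $\mathbb S'\subset\mathbb S$ of full measure and Borel functions $P:\mathbb S'\to\mathbb R^n$ and $R_1,\dots,R_m:\mathbb S'\to[0,\infty)$ with the following properties. Put*
$$N=\{P(\theta)+s\theta:\theta\in\mathbb S',\ s>0\},\qquad g_\theta(s)=\prod_{i=1}^m\big(s+R_i(\theta)\big)^{1/m}.$$

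1. *For every Borel function $\phi\ge0$,*
$$\int_N\phi\,dx=\omega\int_{\mathbb S'}\int_0^\infty\phi(P(\theta)+s\theta)\,g_\theta(s)^m\,ds\,d\sigma(\theta).\tag{2.3}$$
2. *We have $\int_{\mathbb R^n\setminus N}\rho=0$, and for a.e. $\theta$,*
$$\omega\int_0^\infty\rho(P(\theta)+s\theta)\,g_\theta(s)^m\,ds=1.$$
3. *At a.e. point $x=P(\theta)+s\theta$ of $N$, we have $\nu(x)=\theta$ and $D^2d(x)\theta=0$. The eigenvalues of $D^2d(x)$ on $\theta^\perp$ are $(s+R_i(\theta))^{-1}$.*

*Proof.* By (2.2), $\nu(D)$ is dense in $\mathbb S$. So $d$ lies above finitely many affine functions whose slopes have $0$ in the interior of their convex hull. Hence $d(x)\to\infty$ as $|x|\to\infty$. Normalize $\min d=0$. For integers $j\ge1$, let $h_j$ be the support function of the convex body $K_j=\{d\le j\}$.

*The half-lines.* For $\theta\in\mathbb S$ let $N_\theta=\{x:\theta\in\partial d(x)\}$, a closed set. The set of $\theta$ with $N_\theta\ne\emptyset$ is $\sigma$-compact, and it has full measure by (2.2). By Alexandrov's theorem and homogeneity, it contains a Borel set $\mathbb S'$ of full measure at whose points every $h_j$ is twice differentiable.

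Let $\theta\in\mathbb S'$ and $x\in N_\theta\cap K_j$. Every $y\in K_j$ satisfies $\theta\cdot(y-x)\le j-d(x)$. By (2.1), the point $x+(j-d(x))\theta$ lies in $K_j$, so it maximizes $y\cdot\theta$ there. Therefore
$$x=\nabla h_j(\theta)+(d(x)-j)\theta.\tag{2.4}$$
Taking $j$ large, we see that any two points of $N_\theta$ differ by a multiple of $\theta$. Together with (2.1) and $d\ge0$, this shows that $N_\theta$ is a half-line $P(\theta)+[0,\infty)\theta$.

The function $t_0(\theta)=d(P(\theta))=\min_{N_\theta}d$ is lower semicontinuous. Formula (2.4) holds on all of $N_\theta$ as soon as $j\ge t_0(\theta)$. In particular, $P$ is Borel.

*The Jacobian.* Define
$$Z_j=\{(\theta,t):\theta\in\mathbb S',\ j-1\le t_0(\theta)<j,\ t\ge t_0(\theta)\},$$
and on $Z_j$ set
$$\Xi(\theta,t)=\nabla h_j(\theta)+(t-j)\theta=P(\theta)+(t-t_0(\theta))\theta .$$
This map is differentiable at every point of $Z_j$, relative to $Z_j$. Its differential is
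$$(\xi,\tau)\in\theta^\perp\times\mathbb R\ \longmapsto\ \big(D^2h_j(\theta)+(t-j)\mathrm{Id}\big)\xi+\tau\theta .\tag{2.5}$$
Here $D^2h_j(\theta)$ preserves $\theta^\perp$, since $D^2h_j(\theta)\theta=0$ by homogeneity.

The body $K_j$ contains the ball of radius $j-t_0(\theta)$ about $P(\theta)$. Thus
$$h_j(y)\ge P(\theta)\cdot y+(j-t_0(\theta))|y|,$$
with equality at $y=\theta$. It follows that the eigenvalues $R_i(\theta)$ of $D^2h_j(\theta)-(j-t_0(\theta))\mathrm{Id}$ on $\theta^\perp$ are nonnegative. At $t=t_0(\theta)+s$, the Jacobian of (2.5) is $\prod_i(s+R_i)$.

A map that is differentiable relative to a set at each of its points is Lipschitz on each of countably many pieces of that set. So the area formula applies to $\Xi$ [14, 3.1.8 and 3.2.5]. By (2.1), $\Xi$ is injective on $\{t>t_0\}$, with inverse $(\nu,d)$. Summing over $j$ proves (2.3).

*The mass on each half-line.* The set $P(\mathbb S')$ is null, because it is the image of the null set $\{t=t_0\}$. Hence, for Borel $E\subset\mathbb S'$, the set $\nu^{-1}(E)$ agrees up to a null set with the union of the open half-lines with directions in $E$. Comparing (2.2) with (2.3) gives assertion 2.

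*The Hessian.* For a.e. $x\in N$, the function $d$ is twice differentiable at $x$ and $\Xi^{-1}(x)$ is a density point of the relevant $Z_j$. Differentiating the identity $\nu(\Xi(\theta,t))=\theta$ there and using (2.5) gives assertion 3. ∎

## 3. The Hessian energy along the half-lines

For a symmetric matrix $B$, let $S_2(B)=\frac12\big((\operatorname{tr}B)^2-|B|^2\big)$. For a symmetric $n\times n$ matrix $M$ and $\xi\in\mathbb R^n$, put
$$T(M,\xi)=\tfrac12\,\delta^{ijk}_{abc}\,\xi_i\xi_aM_{jb}M_{kc}.$$
Repeated indices are summed. The generalized Kronecker symbol $\delta^{ijk}_{abc}$ is antisymmetric in its upper indices and in its lower indices.

The expression $T$ is orthogonally invariant. Taking $\xi$ to be a coordinate vector shows that, when $|\xi|=1$, $T(M,\xi)$ equals $S_2$ of the compression of $M$ to $\xi^\perp$. If instead $M=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$, then
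$$T(M,\xi)=\sum_i\xi_i^2\sum_{j<k,\ j,k\ne i}\lambda_j\lambda_k.\tag{3.1}$$
In particular, $T(M,\xi)\ge0$ whenever $M\ge0$.

**Lemma 3.1.** *For real $u\in C_c^\infty(\mathbb R^n)$ and $d\in C^\infty(\mathbb R^n)$,*
$$\int T(D^2u,\nabla d)\,dx=\int T(D^2d,\nabla u)\,dx.$$

*Proof.* Write $\delta=\delta^{ijk}_{abc}$, and let subscripts on $u$ and $d$ denote derivatives. Integrate by parts in $x_j$. The terms containing $d_{ij}$ or $u_{jkc}$ vanish by antisymmetry, so
$$\int\delta\,d_id_au_{jb}u_{kc}=-\int\delta\,d_iu_bd_{ja}u_{kc}=\int\delta\,d_iu_ad_{jb}u_{kc}.$$
Now integrate by parts in $x_c$. The terms containing $u_{ac}$ or $d_{jbc}$ vanish, so the last integral equals
$$-\int\delta\,u_ku_ad_{jb}d_{ic}=\int\delta\,u_iu_ad_{jb}d_{kc}.\qquad∎$$

**Proposition 3.2.** *In the setting of Lemma 2.2, let $u\in C_c^\infty(\mathbb R^n)$ be real and put $U_\theta(s)=u(P(\theta)+s\theta)$. Then*
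$$\|\Delta u\|_2^2\ \ge\ \omega\int_{\mathbb S'}\int_0^\infty\Big((U_\theta'')^2+\frac{m\,(U_\theta')^2}{g_\theta^2}\Big)g_\theta^m\,ds\,d\sigma+\mathcal R_d(u).$$

*Proof.* Apply Lemma 3.1 to mollifications of $d$, which are convex. Use dominated convergence on the left and Fatou's lemma on the right. This gives
$$\int T(D^2u,\nu)\ge\int T(D^2d,\nabla u),\tag{3.2}$$
and the integrand on the right is nonnegative.

Let $\Pi=\mathrm{Id}-\nu\otimes\nu$. Let $B$ be the compression of $D^2u$ to $\nu^\perp$, and let $B^\circ$ be its trace-free part. Since $2S_2(B)=(m-1)|B|^2-m|B^\circ|^2$, we have
$$|D^2u|^2=(\nu\cdot D^2u\,\nu)^2+\frac2{m-1}T(D^2u,\nu)+2|\Pi D^2u\,\nu|^2+\frac m{m-1}|B^\circ|^2 .$$
The integrand of $\mathcal R_d(u)$ is $2|\Pi D^2u\,\nu|^2+|B^\circ|^2$. Using $\|\Delta u\|_2=\|D^2u\|_2$ and (3.2), we obtain
$$\|\Delta u\|_2^2\ge\int_N\Big((\nu\cdot D^2u\,\nu)^2+\frac2{m-1}T(D^2d,\nabla u)\Big)dx+\mathcal R_d(u).$$

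At a.e. point of $N$ we have $\nu\cdot D^2u\,\nu=U_\theta''$. By (3.1), Lemma 2.2(3) and the arithmetic–geometric mean inequality,
$$T(D^2d,\nabla u)\ge(U_\theta')^2\sum_{j<k}\frac1{(s+R_j)(s+R_k)}\ge\binom m2\frac{(U_\theta')^2}{g_\theta^2}.$$
Now apply (2.3). ∎

## 4. From a half-line to a radial function

The comparison rests on the following algebraic lemma. Put
$$\kappa=\frac{m(m-3)}{3m-1}.$$
The assumption $n\ge4$ enters through $\kappa\ge0$.

**Lemma 4.1.** *Fix $w,\dot w\in\mathbb R$. For $g>0$ and $\ell\ge1$ define*
$$z=g^{m-1}w,\qquad A=g^{2m}\dot w+m\ell z,$$
$$Q(g,\ell)=A^2+mz^2+\kappa\big(2Az+(m-1)\ell z^2\big).$$
*If $r>0$ and $1\le\ell\le(g/r)^n$, then $Q(g,\ell)\ge Q(r,1)$.*

*Proof.* First keep $\ell=1$. Then
$$g\,\partial_gz=(m-1)z,\qquad g\,\partial_gA=2mA-m(m+1)z.$$
Since $(m-1)^2-m(m+1)=-(3m-1)$, it follows that
$$g\,\partial_gQ=4mA^2+\big(2\kappa(3m-1)-2m(m+1)\big)Az+\big(2m(m-1)-2\kappa(3m-1)\big)z^2 .$$
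Substituting $\kappa(3m-1)=m(m-3)$ gives
$$g\,\partial_gQ(g,1)=4m(A-z)^2\ge0.\tag{4.1}$$
Put $g_0=g\ell^{-1/n}\ge r$. By (4.1), $Q(r,1)\le Q(g_0,1)$.

Next follow the path $(\lambda g_0,\lambda^n)$, $1\le\lambda\le\ell^{1/n}$, from $(g_0,1)$ to $(g,\ell)$. Along it, $z$ is proportional to $\lambda^{m-1}$ and $A$ is proportional to $\lambda^{2m}$. Hence
$$\begin{aligned}\lambda\frac{dQ}{d\lambda}&=m\Big(4A^2+2(m-3)Az+(m-1)\big(2+(m-3)\lambda^n\big)z^2\Big)\\&\ge m\big(4A^2+2(m-3)Az+(m-1)^2z^2\big).\end{aligned}$$
The last form is nonnegative because $(m-3)^2\le4(m-1)^2$. ∎

Now let $g(s)=\prod_{i=1}^m(s+R_i)^{1/m}$ with all $R_i\ge0$. Let $O\subset[0,\infty)$ be nonempty and relatively open. Define
$$r(s)=\Big(n\int_0^s\mathbf 1_O\,g^m\Big)^{1/n},\qquad B=\{x\in\mathbb R^n:|x|<r(\infty)\}.$$
The map $r$ is injective on $O$, and it is a diffeomorphism from $O\setminus\{0\}$ onto an open set. It carries the measure $\mathbf 1_Og^m\,ds$ to $r^m\,dr$ on $[0,r(\infty))$.

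For a function $U$ on $O$, put $U^\sharp(x)=U(s)$ if $|x|=r(s)$ with $s\in O$, and $U^\sharp(x)=0$ otherwise. The first case covers almost all of $B$. For nonnegative or integrable $U$,
$$\int_BU^\sharp\,dx=\omega\int_OUg^m\,ds.\tag{4.2}$$

**Proposition 4.2.** *Let $U\in C^\infty([0,\infty))$ be real, with compact support contained in $O$. Then $U^\sharp\in H^2_0(B)$, $|\nabla U^\sharp|\le|U'|^\sharp$ a.e., and*
$$\|\Delta U^\sharp\|_2^2\le\omega\int_0^\infty\Big((U'')^2+\frac{m(U')^2}{g^2}\Big)g^m\,ds.$$

No boundary condition is imposed at $s=0$ when $0\in O$.

*Proof.* The function $g$ is concave, being a geometric mean of nonnegative affine functions. Put $\ell=g'$. The arithmetic–geometric mean inequality gives
$$\ell=\frac gm\sum_i\frac1{s+R_i}\ge1.$$
Concavity gives $g(s)^n\ge n\int_0^sg^mg'\ge\ell(s)r(s)^n$. Thus
$$1\le\ell\le(g/r)^n\quad\text{on }O\setminus\{0\}.\tag{4.3}$$

Write $U^\sharp(x)=v(|x|)$. The profile $v$ is smooth on $(0,\infty)$ and vanishes outside the compact set $r(\operatorname{supp}U)\subset[0,r(\infty))$.

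Use the volume variable $V=r^n/n$, so that $dV=g^mds=r^mdr$ on $O$. With $w=dU/dV$ and $\dot w=d^2U/dV^2$, the chain rule gives
$$\begin{aligned}U'&=g^mw,& U''&=g^{2m}\dot w+m\ell g^{m-1}w,\\ v'&=r^mw,& v''&=r^{2m}\dot w+mr^{m-1}w.\end{aligned}\tag{4.4}$$
By (4.3) we have $|v'|\le|U'|$. Moreover
$$v''=\Big(\frac rg\Big)^{2m}\Big(U''-\frac{m\ell}gU'\Big)+\frac mrv',$$
so (4.3) also gives $|v''|\le C/r$.

Hence $U^\sharp$ is Lipschitz with compact support in $B$, and its classical Hessian away from the origin is square integrable. A point is removable, so $U^\sharp\in H_0^2(B)$ and
$$\|\Delta U^\sharp\|_2^2=\|D^2U^\sharp\|_2^2=\omega\int\Big((v'')^2+\frac{m(v')^2}{r^2}\Big)r^m\,dr .$$

In the notation of Lemma 4.1, the formulas (4.4) say that
$$Q(g,\ell)\,g^m=\Big((U'')^2+\frac{m(U')^2}{g^2}\Big)g^m+\kappa\frac d{ds}\big((U')^2g^{m-1}\big),$$
$$Q(r,1)\,r^m=\Big((v'')^2+\frac{m(v')^2}{r^2}\Big)r^m+\kappa\frac d{dr}\big((v')^2r^{m-1}\big).$$
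The last derivative integrates to zero, because $v'$ is bounded and has bounded support. Integrating and subtracting, we find
$$\begin{aligned}&\int_0^\infty\Big((U'')^2+\frac{m(U')^2}{g^2}\Big)g^mds-\frac1\omega\|\Delta U^\sharp\|_2^2\\&\qquad=\kappa\,U'(0)^2g(0)^{m-1}+\int_O\big(Q(g,\ell)-Q(r,1)\big)g^m\,ds.\end{aligned}\tag{4.5}$$
Both terms on the right are nonnegative, by (4.3) and Lemma 4.1. ∎

## 5. Rigidity

**Proposition 5.1.** *Let $d\in\mathcal D$ and $0\ne u\in H^2(\mathbb R^n;\mathbb R)$ satisfy $\mathcal R_d(u)=0$. Then $d$ has a unique minimum point, and $u$ is radial about it.*

*Proof.* Put $X=\nabla u$ and $\Pi=\mathrm{Id}-\nu\otimes\nu$. By hypothesis there are scalar functions $\lambda,\mu$ with
$$DX=\lambda\,\nu\otimes\nu+\mu\,\Pi\quad\text{a.e.}\tag{5.1}$$

*Step 1: $\Pi X=0$ a.e.* For $t\ge0$ and $x\in D$, let $\Phi_t(x)=x+t\nu(x)$. Monotonicity of $\nabla d$ gives $|\Phi_t(x)-\Phi_t(y)|\ge|x-y|$. Hence $\|\phi\circ\Phi_t\|_2\le\|\phi\|_2$ for all $\phi\in L^2$. By (2.1), $\nu\circ\Phi_t=\nu$.

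The identity
$$X\circ\Phi_t-X=\int_0^t(DX\,\nu)\circ\Phi_s\,ds$$
holds for smooth compactly supported fields. By density it holds in $L^2$ for $X\in H^1$. Applying $\Pi$ and using (5.1), we get $(\Pi X)\circ\Phi_t=\Pi X$. For every $R>0$ it follows that
$$\int_{|x|<R}|\Pi X|^2\le\int_{|x|>t-R}|X|^2\longrightarrow0\qquad(t\to\infty).$$

*Step 2: the level sets.* For $t>\inf d$, the set $\Sigma_t=\{d=t\}$ is the boundary of the convex set $K_t=\{d\le t\}$, which has nonempty interior. So $\Sigma_t$ is locally a Lipschitz graph.

Choose $X_k\in C_c^\infty$ with $\sum_k\|X_k-X\|_{H^1}^2<\infty$. By the coarea formula, the following hold for a.e. $t$:

* $X_k\to X$ and $DX_k\to DX$ in $L^2(\Sigma_t)$;
* at $\mathcal H^m$-a.e. point of $\Sigma_t$, the function $d$ is differentiable, (5.1) holds, and $\Pi X=0$.

Fix such a $t$. After a rotation, take a chart $\Gamma(y)=(y,\varphi(y))$ of $\Sigma_t$ over a ball in $\mathbb R^m$. Then $\partial_i\Gamma\perp\nu$ a.e. So $Z=X\circ\Gamma$ belongs to $H^1$ and satisfies
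$$\partial_iZ=\mu\,\partial_i\Gamma.$$
The first $m$ components read $\partial_iZ_j=\mu\delta_{ij}$. Choosing $j\ne i$, we get in the sense of distributions, with no summation,
$$\partial_i\mu=\partial_i\partial_jZ_j=\partial_j\partial_iZ_j=0 .$$
So in the chart $X=\mu x-c$ a.e., with constants $\mu\in\mathbb R$ and $c\in\mathbb R^n$. These constants agree on overlapping charts. They are therefore constant on each component $\Sigma$ of $\Sigma_t$.

Since $\Pi X=0$, the function $\frac\mu2|x|^2-c\cdot x$ is constant on $\Sigma$. If $(\mu,c)\ne(0,0)$, then $\Sigma$ lies in a sphere or a hyperplane. It is open and closed in that set, so it equals it. A hyperplane is impossible, since there $X=-c\ne0$, while $X\in L^2(\Sigma_t)$.

Thus, for a.e. $t$, either $X=0$ a.e. on $\Sigma_t$, or $\Sigma_t$ contains a sphere. In the second case the convex set $K_t$ is a ball.

*Step 3: the centre.* By (2.1), the Lipschitz bound and continuity, $d=t-\operatorname{dist}(\cdot,\Sigma_t)$ on $K_t$. So if $K_t$ is a ball, its centre is the unique minimum point $x_0$ of $d$. In particular the centre does not depend on $t$.

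This case occurs for some $t$, because $u\ne0$ and the set $\{d=\inf d\}$ is null. By the coarea formula, $\nabla u(x)$ is parallel to $x-x_0$ for a.e. $x$. Hence $u$ is radial about $x_0$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Extend $\rho$ by zero, divide it by $\int\rho$, and apply Lemmas 2.1 and 2.2. Let
$$O_\theta=\{s\ge0:P(\theta)+s\theta\in\Omega\}.$$
This set is relatively open, and by Lemma 2.2(2) it is nonempty for a.e. $\theta$. Let $r_\theta$ and $B_\theta$ be the map and the ball of Section 4 associated with $g_\theta$ and $O_\theta$. Define
$$\Psi_\theta(x)=P(\theta)+s\theta\qquad\text{if }|x|=r_\theta(s),\ s\in O_\theta .$$
On the remaining null subset of $B_\theta$, let $\Psi_\theta$ be a fixed point of $\Omega$.

If $\Omega=\mathbb R^n$, then $B_\theta=\mathbb R^n$ because $g_\theta(s)\ge s$. Assertions (a) and (b) now follow from (4.2) and Lemma 2.2(1)–(2).

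For real $u\in C_c^\infty(\Omega)$ we have $u_\theta=U_\theta^\sharp$ a.e. So Propositions 3.2 and 4.2, together with (b), give (c), even with $\mathcal R_d(u)$ in place of $\mathcal R(u)$. Adding real and imaginary parts gives the complex case.

For general $u\in H^2_0(\Omega)$, choose $u^k\in C_c^\infty(\Omega)$ with $\sum_k\|u^k-u\|_{H^2}<\infty$. The map $\phi\mapsto\phi_\theta$ is linear. Applying (b) and the smooth case of (c) to differences gives
$$\int_{\mathbb S}\sum_k\|u^{k+1}_\theta-u^k_\theta\|_{H^2}\,d\sigma<\infty,\qquad\int_{\mathbb S}\sum_k\|u^k_\theta-u_\theta\|_2\,d\sigma<\infty .$$
So $u^k_\theta\to u_\theta$ in $H^2_0(B_\theta)$ for a.e. $\theta$. The function $\mathcal R_d^{1/2}$ is a seminorm bounded by $\|\Delta\cdot\|_2$, so $\mathcal R_d(u^k)\to\mathcal R_d(u)$. Fatou's lemma now proves (c).

The same seminorm bound shows that $\mathcal R^{1/2}$ is Lipschitz on $H^2$. If $u$ is radial about $x_0$, then $\mathcal R_d(u)=0$ for $d=|x-x_0|$. Conversely, the infimum defining $\mathcal R(u)$ is attained, by compactness of $\mathcal D$ and dominated convergence. If it is zero, Proposition 5.1 shows that $\operatorname{Re}u$ and $\operatorname{Im}u$ are radial about a common point. This proves (d). ∎

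**Proof of Corollary 2.** For part 1, take $\Omega=\mathbb R^n$ and $\rho=G(u)$. By (a), $\int G(u_\theta)=\int G(u)$ for a.e. $\theta$. By (c), the inequality $\|\Delta u_\theta\|_2^2\le\|\Delta u\|_2^2-\mathcal R(u)$ holds on a set of positive measure. Take $v=u_\theta$ for a suitable $\theta$ in this set.

For part 2, let $u$ be a minimizer, let $E$ denote the numerator of the quotient, and take $\rho=|u|^p$. Then $\|u_\theta\|_p=\|u\|_p$ for a.e. $\theta$. Hence
$$E(u)\le\int_{\mathbb S}E(u_\theta)\,d\sigma\le E(u)-\mathcal R(u),$$
and $u$ is radial by (d).

Finally, take $\beta=0$ and $\gamma=1$. Minimizing the quotient over the dilates of $u$ gives a fixed multiple of $\big(\|\Delta u\|_2^\vartheta\|u\|_2^{1-\vartheta}/\|u\|_p\big)^2$. So every Gagliardo–Nirenberg optimizer is a dilate of a minimizer. ∎

## 7. Proof of Theorem 3

We use two published results.

* Radial functions centred at $0$ embed compactly from $H^2(\mathbb R^n)$ into $L^p$ for $2<p<2^*$. This is Strauss's lemma [25] combined with interpolation.
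* Adams' inequality [1] holds on $\mathbb R^4$ in the form proved by Lam and Lu [16]: for every $\tau>0$,
$$\sup\Big\{\int_{\mathbb R^4}\big(e^{32\pi^2u^2}-1\big):\ \|\Delta u\|_2^2+\tau\|u\|_2^2\le1\Big\}<\infty.\tag{7.1}$$

The variational scheme is the classical constrained minimization of Coleman, Glaser and Martin [10], with Corollary 2 in place of Schwarz symmetrization.

Fix $\gamma>0$ and put
$$G(t)=F(t)-\frac\gamma2t^2,\qquad J(u)=\int G(u),\qquad\eta=\frac{n-4}n.$$
When $n=4$ we write $L=32\pi^2/\alpha_0$ and use the convention $0^0=1$.

By the growth assumptions and (7.1) or the Sobolev inequality, $J$ is $C^1$ on $H^2$. Moreover $J'(u)\ne0$ when $u\ne0$. Indeed, $G'(t)\ne0$ for small $t\ne0$, and a nonzero $H^1$ function takes such values on a set of positive measure.

**Step 1: the Pohozaev identity.** Every solution $u$ of (1.1) lies in $H^4$. For $n=4$ this holds because $f(u)\in L^2$. For $n\ge5$ it follows from the usual subcritical bootstrap.

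Test the equation with $\chi(x/R)\,x\cdot\nabla u$, where $\chi\in C_c^\infty$ equals $1$ on the unit ball. After integration by parts, the terms containing derivatives of $\chi$ are bounded by
$$C\int_{|x|>R}\big(|D^2u|^2+|\nabla u|^2+|G(u)|\big).$$
Letting $R\to\infty$ gives $(2-\frac n2)\|\Delta u\|_2^2=-nJ(u)$. Thus
$$J(u)=\frac\eta2\|\Delta u\|_2^2,\qquad I(u)=\frac2n\|\Delta u\|_2^2.\tag{7.2}$$

**Step 2: an inequality with remainder.** Define
$$c_*=\inf\big\{\|\Delta u\|_2^2\,J(u)^{-\eta}:\ J(u)>0\big\}.$$
The quotient is invariant under dilations. By Corollary 2(1), the infimum may be taken over radial functions, and
$$\|\Delta u\|_2^2\ge c_*J(u)^\eta+\mathcal R(u)\qquad\text{whenever }J(u)>0.\tag{7.3}$$
If $u\ne0$ and $J(u)=0$, then $J'(u)\ne0$ shows that $u$ is a limit of functions with $J>0$. By continuity of $\mathcal R$, (7.3) holds for such $u$ as well.

**Step 3: equality is attained.** Let $(v_k)$ be a minimizing sequence for $c_*$, radial about $0$.

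*The case $n=4$, $\gamma<\gamma^*$.* Some $u$ has $J(u)>0$ and $\|\Delta u\|_2^2\le L$. Multiplying it by a constant slightly less than $1$ shows that $c_*<L$.

Dilate so that $\|v_k\|_2=1$, and pass to a weak limit $v$ in $H^2$. Choose $L'\in(c_*,L)$, $\tau>0$, $\alpha>\alpha_0$ and $b\in(1,2)$ such that
$$\|\Delta v_k\|_2^2+\tau\le L'\ \text{ for large }k,\qquad b\alpha L'\le32\pi^2.$$
By (7.1), $e^{\alpha v_k^2}-1$ is bounded in $L^b$. The conjugate exponent $b'$ exceeds $2$, so $v_k\to v$ in $L^{b'}$. For every $\varepsilon>0$ we have
$$|f(t)|\le\varepsilon|t|+C_\varepsilon(e^{\alpha t^2}-1).$$
The mean value theorem and Hölder's inequality then give $\int F(v_k)\to\int F(v)$. Thus $\int F(v)\ge\gamma/2$. It follows that $v\ne0$ and $J(v)\ge0$, while $\|\Delta v\|_2^2\le c_*$.

By (7.3), $v$ minimizes $\|\Delta u\|_2^2$ on $\{u\ne0:J(u)\ge0\}$, with value $c_*$. Also $J(v)=0$, since otherwise a smaller multiple of $v$ would be admissible.

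*The case $n\ge5$.* Take a function equal to $t_0$ on a large ball and cut off in a layer of width one. It has $J>0$, so $c_*<\infty$.

Dilate so that $J(v_k)=1$. The bound $F(t)\le\frac\gamma4t^2+C|t|^{2^*}$ and the Sobolev inequality show that $(v_k)$ is bounded in $H^2$. Let $v$ be a weak limit. Compactness in $L^p$ and the bound $|f(t)|\le\varepsilon|t|+C_\varepsilon|t|^{p-1}$ give $\int F(v_k)\to\int F(v)$. So $J(v)\ge1$ and $0<\|\Delta v\|_2^2\le c_*$.

By (7.3), $J(v)=1$, and $v$ minimizes $\|\Delta u\|_2^2$ on $\{J\ge1\}$, with value $c_*$.

In both cases the multiplier rule for an inequality constraint gives $\Delta^2v=\lambda G'(v)$ with $\lambda\ge0$. Since $v\ne0$, we have $\lambda>0$. Hence $u_*(x)=v(\lambda^{-1/4}x)$ solves (1.1) and satisfies $\|\Delta u_*\|_2^2=c_*J(u_*)^\eta$.

**Step 4: all ground states are radial.** Let $u$ be any nonzero solution, and put $E=\|\Delta u\|_2^2$ and $E_*=\|\Delta u_*\|_2^2$. By (7.2), $E_*^{1-\eta}=c_*(\eta/2)^\eta$. So (7.2) and (7.3) give
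$$E\ge E_*^{1-\eta}E^\eta+\mathcal R(u).$$
Therefore $E\ge E_*$, and $E=E_*$ forces $\mathcal R(u)=0$. Since $I(u)=2E/n$, the function $u_*$ is a ground state, and every ground state is radial.

**Step 5: the Adams ratio.** Let $n=4$ and let $c<\gamma^*$. Choose $u$ admissible in (1.2) with $\int(2F(u)-cu^2)>0$. Corollary 2(1) gives an admissible radial function with the same property. Hence $\gamma^*_{\rm rad}=\gamma^*$.

Finally, take $\gamma=\gamma^*\in(0,\infty)$. Then $J(w)>0$ implies $\|\Delta w\|_2^2>L$, so $c_*\ge L$. A maximizer $u$ of (1.2) has $J(u)=0$ and $\|\Delta u\|_2^2\le L$. By Step 2, $\mathcal R(u)=0$, so $u$ is radial. ∎

## 8. Proof of Theorem 4

**The inequality in part 1.** By scaling, every ball $B$ satisfies $\Lambda_q(B)=C_q|B|^{-a}$, where
$$a=\frac4n+\frac2q-1>0.$$
Let $0\ne u\in H_0^2(\Omega)$ and apply Theorem 1 with $\rho=|u|^q$. Then $\|u_\theta\|_q=\|u\|_q$ for a.e. $\theta$. Assertion (b) with $\phi=1$ gives $\int|B_\theta|\,d\sigma\le|\Omega|$. By (c) and Jensen's inequality,
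$$\|\Delta u\|_2^2-\mathcal R(u)\ \ge\ C_q\|u\|_q^2\int_{\mathbb S}|B_\theta|^{-a}\,d\sigma\ \ge\ C_q|\Omega|^{-a}\|u\|_q^2.\tag{8.1}$$
This proves $\Lambda_q(\Omega)\ge\Lambda_q(\Omega^*)$.

**Equality.** Suppose $\Lambda_q(\Omega)=\Lambda_q(\Omega^*)$. Since $|\Omega|<\infty$, the embedding $H_0^2(\Omega)\subset L^q$ is compact, so a real minimizer $u$ exists. By (8.1) it is radial, say $u(x)=U(|x|)$. The profile $U$ is $C^1$ on $(0,\infty)$.

The open set $\{s>0:(U(s),U'(s))\ne(0,0)\}$ differs from $\{U\ne0\}$ by a countable set. Its components define disjoint bounded shells $A_i$; we add the origin if the inner radius is $0$. Then $u_i=u\mathbf 1_{A_i}\in H_0^2(A_i)$, and the shells lie in $\Omega$ up to null sets. Put
$$e_i=\frac{\|\Delta u_i\|_2^2}{\|\Delta u\|_2^2},\qquad b_i=\frac{|A_i|}{|\Omega|},\qquad x_i=\frac{e_i+ab_i}{1+a}.$$
Then $\sum x_i\le1$. Apply (8.1) on each $A_i$, and then the weighted arithmetic–geometric mean inequality:
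$$1=\sum_i\frac{\|u_i\|_q^q}{\|u\|_q^q}\le\sum_i(e_ib_i^a)^{q/2}\le\sum_ix_i^{1+2q/n}.$$
This forces $x_i=1$ for some $i$. So there is exactly one shell $A$, and it coincides with $\Omega$ up to a null set.

Suppose $A=\{r_1<|x|<r_2\}$ with $r_1>0$. Apply Section 4 to the profile of a radial function $\phi\in C_c^\infty(A)$, with $g(s)=r_1+s$ and $O=(0,r_2-r_1)$. Here $\ell=1$ and $g^n-r^n=r_1^n$, and the resulting ball has volume $|\Omega|$. By (4.1),
$$Q(g,1)-Q(r,1)=4m\int_r^g\big(\xi^{2m}\dot w+(m-1)\xi^{m-1}w\big)^2\,\frac{d\xi}\xi .$$
This quadratic form in $(w,\dot w)$ is positive definite and depends continuously on $g\in[r_1,r_2]$. It is therefore at least $cw^2$ for some $c>0$. By (4.2), (4.4) and (4.5),
$$\|\Delta\phi\|_2^2\ge\Lambda_q(\Omega^*)\|\phi\|_q^2+c'\|\nabla\phi\|_2^2,$$
with $c'>0$ independent of $\phi$. By density the same holds for $u$, which contradicts equality. Hence $A$ is a ball.

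**Part 2.** Take $\rho=1$ on $\Omega$. Then $|B_\theta|=|\Omega|$ for a.e. $\theta$, and equality holds in (b). Let $\lambda^*$ be the first clamped eigenvalue of $\Delta^2-\beta\Delta$ on $\Omega^*$. For every $u\in H_0^2(\Omega)$,
$$\|\Delta u\|_2^2+\beta\|\nabla u\|_2^2\ge\int_{\mathbb S}\big(\|\Delta u_\theta\|_2^2+\beta\|\nabla u_\theta\|_2^2\big)d\sigma\ge\lambda^*\int_{\mathbb S}\|u_\theta\|_2^2\,d\sigma=\lambda^*\|u\|_2^2 .$$

**Part 3.** By [1] and scaling, the Adams supremum of a ball $B\subset\mathbb R^4$ equals $C|B|$ for a finite constant $C$ independent of $B$. Suppose that $u\in H_0^2(\Omega)$ satisfies $\|\Delta u\|_2\le1$ and $\int_\Omega e^{32\pi^2u^2}>C|\Omega|$.

Apply Theorem 1 with the integrable function $\rho=e^{32\pi^2u^2}-C$. For some $\theta$ we obtain
$$|B_\theta|<\infty,\qquad\|\Delta u_\theta\|_2\le1,\qquad\int_{B_\theta}e^{32\pi^2u_\theta^2}>C|B_\theta|.$$
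This contradicts the definition of $C$. ∎

## References

1. D. R. Adams, *A sharp inequality of J. Moser for higher order derivatives*, Ann. of Math. 128 (1988).
2. M. S. Ashbaugh, R. D. Benguria, *On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions*, Duke Math. J. 78 (1995).
3. M. S. Ashbaugh, R. S. Laugesen, *Fundamental tones and buckling loads of clamped plates*, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 23 (1996).
4. N. Bez, S. Machihara, T. Ozawa, *Revisiting the Rellich inequality*, arXiv:2209.02928.
5. D. Bonheure, J.-B. Casteras, E. Moreira dos Santos, R. Nascimento, *Orbitally stable standing waves of a mixed dispersion nonlinear Schrödinger equation*, arXiv:1710.09775.
6. T. Boulenger, E. Lenzmann, *Blowup for biharmonic NLS*, Ann. Sci. Éc. Norm. Supér. (4) 50 (2017).
7. Y. Brenier, *Polar factorization and monotone rearrangement of vector-valued functions*, Comm. Pure Appl. Math. 44 (1991).
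8. D. Bucur, R. S. Laugesen, *Rayleigh's conjecture for vibrating plates: simpler planar proof and nonlinear extensions*, arXiv:2610.29840.
9. F. Cavalletti, D. Manini, *Isoperimetric inequality in noncompact MCP spaces*, Proc. Amer. Math. Soc. 150 (2022).
10. S. Coleman, V. Glaser, A. Martin, *Action minima among solutions to a class of Euclidean scalar field equations*, Comm. Math. Phys. 58 (1978).
11. L. Chen, G. Lu, M. Zhu, *Ground states of bi-harmonic equations with critical exponential growth involving constant and trapping potentials*, Calc. Var. Partial Differential Equations 59 (2020).
12. L. Chen, G. Lu, M. Zhu, *Existence and non-existence of ground states of bi-harmonic equations involving constant and degenerate Rabinowitz potentials*, arXiv preprint, August 2021.
13. G. Dai, Y. Sun, Y. Zhang, *Rayleigh's conjecture for clamped plates in dimensions four and five*, arXiv:2611.29957.
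14. H. Federer, *Geometric Measure Theory*, Springer, 1969.
15. B. Klartag, *Needle decompositions in Riemannian geometry*, Mem. Amer. Math. Soc. 249 (2017).
16. N. Lam, G. Lu, *A new approach to sharp Moser–Trudinger and Adams type inequalities: a rearrangement-free argument*, J. Differential Equations 255 (2013).
17. E. Lenzmann, J. Sok, *A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order*, Int. Math. Res. Not. (2021).
18. E. Lenzmann, T. Weth, *Symmetry breaking for ground states of biharmonic NLS via Fourier extension estimates*, arXiv:2110.10782.
19. O. Lopes, *Radial symmetry of minimizers for some translation and rotation invariant functionals*, J. Differential Equations 124 (1996).
20. S. Machihara, T. Ozawa, H. Wadade, *Remarks on the Rellich inequality*, arXiv:1611.03625.
21. M. Mariş, *On the symmetry of minimizers*, Arch. Ration. Mech. Anal. 192 (2009).
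22. N. S. Nadirashvili, *Rayleigh's conjecture on the principal frequency of the clamped plate*, Arch. Rational Mech. Anal. 129 (1995).
23. L. E. Payne, H. F. Weinberger, *An optimal Poincaré inequality for convex domains*, Arch. Rational Mech. Anal. 5 (1960).
24. R. C. Reilly, *On the Hessian of a function and the curvatures of its graph*, Michigan Math. J. 20 (1973).
25. W. A. Strauss, *Existence of solitary waves in higher dimensions*, Comm. Math. Phys. 55 (1977).
26. D. Suragan, *Rayleigh's conjecture in dimensions four and five*, arXiv:2611.11250.
27. C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
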